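\documentclass[10pt,reqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\one}{\mathbf 1}
\renewcommand{\Re}{\operatorname{Re}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{defn}[theo]{Definition}
\newtheorem*{theonn}{Theorem}

\title{An Isolated Smooth Steady Flow of a Planar Ideal Fluid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Steady solutions of the two-dimensional Euler equations ordinarily come in infinite-dimensional families, and Drivas and Elgindi have conjectured that a smooth one is never isolated. We disprove this. We construct a bounded planar domain with analytic boundary, and a smooth steady flow in it, such that the only nearby steady flows of bounded vorticity are its constant multiples. Nearness is measured in a H\"older norm of the velocity.

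The proof uses the mechanism behind the analyticity of particle trajectories. In Lagrangian variables the steady equation is locally bounded and holomorphic, even when the Bernoulli function is only H\"older continuous. We use this to reduce the problem on a closed chain of channels to eight holomorphic equations. We then design the channels so that a combination of these equations has a strict minimum.
\end{abstract}

\tableofcontents

\section{Introduction}

A steady flow of an ideal fluid in a bounded domain $\Omega\subset\R^2$ is a field $u=\nabla^\perp\varphi$, with $\varphi$ constant on each component of $\del\Omega$, whose vorticity $\omega=\Delta\varphi$ satisfies
\begin{equation}\label{euler}
\operatorname{div}(u\omega)=0 .
\end{equation}
Constant multiples of a steady flow are steady. Usually there are many other steady flows nearby, because every solution of $\Delta\varphi=B'(\varphi)$ satisfies \eqref{euler} and the Bernoulli function $B$ can be varied. Our subject is whether this freedom can be lost altogether.

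Choffrut and \v Sver\'ak \cite{cs} parametrized the steady flows near a nondegenerate one in an annular domain. Further families were constructed in \cite{cdg,czew}. Drivas and Elgindi \cite{de} conjectured that in two dimensions no smooth steady flow is isolated. In three dimensions, Enciso, Kepplinger and Peralta-Salas \cite{ekp} found isolated steady flows on certain Riemannian manifolds, using chaotic streamlines. In the plane, Enciso, Fern\'andez and Nualart \cite{efn} recently found steady flows in annular domains that are isolated, modulo scaling, in the $L^\infty$ topology of the vorticity. Their vorticities are discontinuous, and they record the smooth conjecture as open. We prove the following, as Theorem \ref{main}.

\begin{theonn}
Let $0<\beta<1$. There are a bounded doubly connected domain $\Omega\subset\R^2$ with real-analytic boundary, a steady flow $u_*\in C^\infty(\overline\Omega)$ without zeros, and $r>0$, such that every steady flow $u$ with bounded vorticity and $\|u-u_*\|_{C^\beta}<r$ is a constant multiple of $u_*$.
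\end{theonn}

In particular $u_*$ is isolated modulo scaling in $C^\infty$, in $C^1$, and in the norm $\|u\|_{L^2}+\|\omega\|_{L^\infty}$. We do not know whether a simply connected example exists.

The method comes from the study of Lagrangian analyticity. Following Serfati \cite{serfati} (see also \cite{shnirelman}), Hernandez \cite{hernandez} reduced the time analyticity of trajectories to two properties of the complexified Lagrangian operator: it is locally bounded, and it preserves holomorphic dependence on a parameter. These hold even for rough vorticity. We use the same two properties for steady flows, with $B$ and the shape of the domain as the complex parameters. The analyticity of steady streamlines goes back to Nadirashvili \cite{nadirashvili}. The idea of describing steady flows by analytic families of streamlines is due to Danielski and Shnirelman; see \cite[Section 6]{kms}.

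In Section 2 we give the Lagrangian formulation and a criterion for isolation. It is an infinite-dimensional version of the isola center of bifurcation theory \cite{gs}. In Section 3 we join channels, which we call beads, through thin necks, and compute how they interact. The gluing technique there is standard.

In Section 4 we construct a bead whose flow lies at a fold of the solution set. In Section 5 we show that a chain of small beads can exert on it a force which, as a function of $B$, has a strict minimum. A single fold would absorb any small force. In Section 6 we find a configuration of eight weakly coupled folds which cannot, and complete the proof.

\section{A Lagrangian method for proving isolation}

\subsection{The basic structure}

Fix $0<\alpha<\beta$. Let $S=\R\times[0,1]$, and write
\[
\zeta=x+i(y-\tfrac12),\qquad s(y)=\sin\pi y .
\]
We work on $S$ or on a cylinder $S/\ell\mathbb Z$. Let $Z'$ be bounded and holomorphic on a slightly wider strip, and put $\lambda=|Z'|^2$. If $Z$ embeds the cylinder in the plane, then $\varphi=\Psi\circ Z^{-1}$ gives a steady flow whenever
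\begin{equation}\label{semi}
\Delta\Psi=\lambda B'(\Psi),\qquad \Psi=y\ \text{ for } y=0,1 .
\end{equation}
When $\Psi_y>0$, write the streamline $\Psi=\psi$ as $y=\psi+\eta(x,\psi)$. The action $\int(\frac12|\nabla\Psi|^2+\lambda B(\Psi))$ then has the Euler--Lagrange operator
\begin{equation}\label{N}
\cN(\eta)=-\del_x\frac{\eta_x}{1+\eta_\psi}+\del_\psi\Pi+B\lambda_y(1+\eta_\psi),
\qquad \Pi=\frac{1+\eta_x^2}{2(1+\eta_\psi)^2}-B\lambda .
\end{equation}
Here $B=B(\psi)$, and $\lambda$ is evaluated at $(x,\psi+\eta)$. The terms containing $B$ add up to $-\lambda B'$.

Let $\cX$ be the space of functions with bounded $C^{1,\alpha}$ norm that vanish at $\psi=0,1$. Let $\cY$ be the space of divergences of bounded $C^\alpha$ fields. We write $\|\cdot\|_x$ for either norm on $[x-1,x+1]\times[0,1]$, and $\la f,g\ra=\iint fg\,dx\,d\psi$. We use the Schauder theory for equations in divergence form \cite[Section 8.11]{gt}.

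We introduce two kinds of parameters. A \emph{mark} is a nonzero function $\chi_i\ge0$ in $C_c^\infty$. We replace $\cN(\eta)=0$ by
\begin{equation}\label{marked}
\cN(\eta)-\sum_iE_i\chi_i=0,\qquad E_i:=z_i-\la\chi_i,\eta\ra ,
\end{equation}
with parameters $z_i$. Steady flows correspond exactly to solutions with all $E_i=0$. The linearization
\[
\cL=D\cN(\eta)+\sum_i\chi_i\la\chi_i,\cdot\ra:\cX\to\cY
\]
is symmetric. A \emph{tap} is a holomorphic function $H$ on the wider strip that decays faster than every exponential. On a cylinder it is periodized. We allow $Z$ to be replaced by $Z+\sum_k\eps_kH_k$. Then $\lambda$ is a polynomial in $\eps$.

The formulation has two key properties.
\begin{itemize}
\item \textbf{Local boundedness.} The function $\lambda$ extends to complex $y$. Thus the left side of \eqref{marked} is bounded in $\cY$ on a complex ball about any real point $(\eta,z,\eps,B)$ with $\eta\in\cX$, $B\in C^\alpha$ and $\inf(1+\eta_\psi)>0$.
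\item \textbf{Preservation of analyticity.} On this ball it is holomorphic, being built from analytic functions in the algebra $C^\alpha$. The rough function $B$ is never composed with the unknown, as it is in \eqref{semi}.
\end{itemize}

\subsection{The reduced equations}

\begin{defn}
Consider a ball with real center in $\C^k\times C^\alpha([0,1])$. The class $\cF$ consists of the bounded holomorphic functions $f$ on it that are real at real points, are unchanged by adding constants to $B$, and admit bounded holomorphic maps $\nabla f$, $\sigma(f)$ into $C^\alpha$ such that
\[
D_Bf\,b=\int_0^1\nabla f\;b\,d\psi,\qquad b\mapsto D_B(\nabla f)\,b-\sigma(f)\,b\ \text{ is compact on }C^\alpha .
\]
We call $\sigma(f)$ the symbol. The norm is $\sup(|f|+\|\nabla f\|_{C^\alpha}+\|\sigma(f)\|_{C^\alpha})$.
\end{defn}

This is a Banach algebra, and $\sigma$ obeys the product and chain rules. After shrinking the ball, which we do without comment, one may differentiate, substitute and use the implicit function theorem in the finite-dimensional variables.

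\begin{lem}\label{reduced}
On a cylinder, suppose $\cL$ is invertible at a real solution of \eqref{marked}. Then the nearby solutions form a holomorphic family $\eta(z,\eps,B)$. Moreover $E_i\in\cF$, with $\nabla E_i=\del_{z_i}T$ and $\sigma(E_i)=-\del_{z_i}M$, where
\begin{equation}\label{TM}
T(\psi)=\int\lambda(1+\eta_\psi)\,dx,\qquad M(\psi)=\int\frac{\lambda^2(1+\eta_\psi)^3}{1+\eta_x^2}\,dx .
\end{equation}
If at a real point $\sum\theta_i\nabla E_i=0$, while $\sum\theta_i\sigma(E_i)$ has no zero on $[0,1]$, then $B$ and $\eta$ are $C^\infty$.
\end{lem}

\begin{proof}
The implicit function theorem gives the family. With $v_i=\del_{z_i}\eta=\cL^{-1}\chi_i$, symmetry gives
\begin{equation}\label{DE}
D_BE_i\,b=-\la v_i,\lambda b'\ra=\int b\,\del_\psi\Big(\int\lambda v_i\,dx\Big)d\psi=\int b\,\del_{z_i}T\,d\psi .
\end{equation}
Differentiating \eqref{marked} in $x$ shows that $\eta_x$ is also holomorphic with values in $\cX$. The equation itself then shows that $\Pi$ is holomorphic with values in $C^{1,\alpha}$. Now
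\begin{equation}\label{Troot}
T=\int\lambda\Big(\frac{1+\eta_x^2}{2(\Pi+B\lambda)}\Big)^{1/2}dx .
\end{equation}
The derivatives of $\eta,\eta_x,\Pi$ with respect to $B$ are compact into $C^\alpha$. Differentiating the explicit $B$ gives multiplication by $-M$. This proves the formula for the symbol.

For the last assertion, suppose $B\in C^{k,\alpha}$. By Schauder estimates and the same argument, $\eta,\eta_x,\Pi$ and their $z$-derivatives lie in $C^{k+1,\alpha}$. Replace the explicit $B$ in \eqref{Troot} by a scalar $b$ and apply $\sum\theta_i\del_{z_i}$. The result is a $C^{k+1,\alpha}$ function $\Theta(b,\psi)$, defined near the graph of $B$. On that graph $\Theta=0$ and $\del_b\Theta=\sum\theta_i\sigma(E_i)\ne0$. Hence $B\in C^{k+1,\alpha}$, and we conclude by induction.
\end{proof}

\begin{lem}\label{fluid}
In Lemma \ref{reduced}, fix a real $\eps$ for which $Z$ embeds the cylinder. Suppose that the system $E_i=0$ has a real zero $(z,B)$ which is isolated modulo constants in $B$, and that the corresponding flow $u_*$ is smooth. Then every steady flow with bounded vorticity that is $C^\beta$-close to $u_*$ is a multiple of $u_*$.
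\end{lem}

\begin{proof}
After multiplying such a flow by a constant near $1$, its stream function $\Psi$ can be taken equal to $y$ on the walls. It satisfies $\Psi_y>0$ and lies in $W^{2,p}$ for all $p<\infty$. Its $\eta$ is close in $\cX$ to that of $u_*$. Equation \eqref{euler} says that $\omega\,d\Psi$ is closed, so $\omega=\tilde B'(\Psi)$ with $\tilde B$ Lipschitz. Thus $\cN(\eta)=0$. Integration in $x$ gives
\[
\tilde B'(\psi)\int\lambda\,dx=\del_\psi\int\frac{1+\eta_x^2}{2(1+\eta_\psi)^2}\,dx .
\]
Dividing by $\int\lambda\,dx$ and integrating by parts, we see that $\tilde B$ is $C^\alpha$-close to $B$ modulo constants. So $\tilde B$ and $\tilde z_i=\la\chi_i,\eta\ra$ form a nearby zero, which must be the given one.
\end{proof}

\subsection{A criterion for isolated zeros}

Let $X=\R^k\times\{b\in C^\alpha:\int b=0\}$, and let $|\cdot|_2$ be the norm of $\R^k\times L^2$. We use a theorem of Krein and Lax \cite{krein,lax}. A bounded operator on $X$ that is symmetric for the scalar product of $|\cdot|_2$ is bounded for $|\cdot|_2$, with no larger norm. If it is compact on $X$, it is compact for $|\cdot|_2$. This applies to the Hessians of functions in $\cF$ and to their compact parts.

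\begin{lem}\label{isola}
Let $f_0,\dots,f_m\in\cF$ vanish at $0\in X$. Assume that, at $0$,
\begin{enumerate}
\item[(i)] $df_0=0$, $\sigma(f_0)>0$ on $[0,1]$, and $df_1,\dots,df_m$ are independent;
\item[(ii)] $D^2f_0[w,w]\ge c|w|_2^2$, with $c>0$, on the common kernel of $df_1,\dots,df_m$.
\end{enumerate}
Let $\tilde f$ depend continuously on $\tau\in[-1,1]$, and be sufficiently close in $\cF$ to $(f_0+\tau,f_1,\dots,f_m)$. Then for some $\tau$ the system $\tilde f=0$ has an isolated real zero near $0$. This zero is a critical point of a combination $\tilde f_0+\sum_{j\ge1}\theta_j\tilde f_j$ whose symbol there is positive.
\end{lem}

\begin{proof}
Put $\Lambda=\tilde f_0+\sum\theta_j\tilde f_j$, and consider the equations $d\Lambda=0$, $\tilde f_1=\dots=\tilde f_m=0$ for $(w,\theta)\in X\times\R^m$. For the unperturbed functions, their linearization at $(0,0)$ is Fredholm of index zero, because $\sigma(f_0)>0$. It is injective by (i) and (ii). Hence the perturbed equations have a small solution $(w_\tau,\theta_\tau)$, continuous in $\tau$. Since $\tilde f_0(w_\tau)$ is close to $\tau$, it vanishes for some $\tau$.

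Let $w_\tau+d$ be another nearby zero. On the segment between them, $D^2\Lambda$ is close to $D^2f_0(0)$ as an operator on $X$, and therefore also for $|\cdot|_2$. The constraints give $|df_j(0)d|\le o(1)|d|_2$. Taylor's formula now yields $0=\Lambda(w_\tau+d)-\Lambda(w_\tau)\ge\frac c4|d|_2^2$.
\end{proof}

\section{Chains of beads}

\subsection{Beads and their transmission coefficients}

The constant $\gamma\in(0,\frac1{10}]$ will be fixed in Section 4.

\begin{defn}
A bead is a map $Z$ that is holomorphic on a strip slightly wider than $S$, with $|Z'|\asymp e^{-\gamma|x|}$ there, and has the following properties. It is injective on $S$, and $|\arg Z'|<\pi/10$ on $S$ for large $|x|$. Its tips $Z(-\infty)<Z(+\infty)$ are real. The set $Z(S)$ lies in the open rhombus which has angles $\pi/4$ at these two points.
\end{defn}

Adding a small tap to a bead gives a bead. For $0<h\le1$, let $R_h$ denote the bead with $Z'=(1+h\cosh\gamma\zeta)^{-1}$.

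A bead may carry one mark. A \emph{state} on it is a real solution of \eqref{marked} on $S$ such that $\inf(1+\eta_\psi)>0$, $\|\eta\|_x\lesssim e^{-\gamma|x|}$, and $\cL$ is injective on $\cX$.

For a state, $\cL$ is elliptic and its coefficients differ from those of $-\Delta$ by $O(e^{-\gamma|x|})$. It is therefore Fredholm of index zero with each weight $e^{\pm\vartheta x}$ or $e^{\pm\vartheta|x|}$, $0\le\vartheta<\pi$. Expansion in $\sin n\pi\psi$ shows that null solutions in these spaces decay, so $\cL$ is invertible on all of them. Splitting $f$ to the left and right of $x$ gives
\begin{equation}\label{green}
\|\cL^{-1}f\|_x\le C_\vartheta\sup_{x'}e^{-\vartheta|x-x'|}\|f\|_{x'},\qquad 0\le\vartheta<\pi .
\end{equation}
The state continues holomorphically in $(z,B)$, with uniform bounds. The same expansion shows that, if $f$ decays faster than every exponential,
\[
\cL^{-1}f=e^{-\pi|x|}\big(a^\pm[f]\,s+O(e^{-\gamma|x|/2})\big),\qquad x\to\pm\infty .
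\]
For a marked bead we put $a^\pm=a^\pm[\chi]$.

Correcting $e^{-\pi x}s$ by means of \eqref{green}, we obtain a solution of $\cL U=0$ with
\[
e^{\pi x}U=s+O(e^{-\gamma|x|/2})\ \ (x\to-\infty),\qquad e^{\pi x}U=t\,s+O(e^{-\gamma|x|/2})\ \ (x\to+\infty).
\]
We call $t$ the transmission coefficient. Green's formula gives $\la\chi,U\ra=\pi a^-$. To a tap $H$ we associate the number
\[
e=\la-B'\del_\eps\lambda,\,U\ra .
\]

\subsection{Interaction through long necks}

Take finitely many beads $Z_j$ with states, defined on a common ball of functions $B$. We also allow an empty marked bead, with $Z_j=0$. Place them at points $x_j$ of a cylinder of length $\ell$, with consecutive distances between $L$ and $CL$. Put
\begin{equation}\label{glue}
Z'(\zeta)=\sum_j\sum_{k\in\mathbb Z}o_jZ_j'(\zeta-x_j-k\ell),\qquad |o_j|=1,
\end{equation}
and translate the marks and taps accordingly. Only $\lambda$ enters the next statement, so $Z$ need not be an embedding.

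\begin{prop}\label{gluing}
For large $L$, equation \eqref{marked} has a holomorphic family of solutions, with $\cL$ invertible, on a ball of $(z,\eps,B)$ independent of $L$. The $E_i$ are bounded in $\cF$. At $\eps=0$ the following hold in $\cF$ as $L\to\infty$.

(i) $E_i$ tends to the corresponding function of $(z_i,B)$ for the bead $i$ alone.

(ii) Let $p$ be $z_j$, or the amplitude of a tap on the bead $j$, where $j\ne i$ is at distance $d$ from $i$. Then $\del_pE_i=O(e^{-\vartheta d})$ for every $\vartheta<\pi$. If $x_j=x_i+d$ and $d\le\ell/8$, then
\begin{equation}\label{chain}
e^{\pi d}\del_pE_i\longrightarrow a_i^+\,t_{i+1}\cdots t_{j-1}\times
\begin{cases}-\pi a_j^-&\text{if }p=z_j,\\ e_j&\text{for a tap.}\end{cases}
\end{equation}
\end{prop}

\begin{proof}
Patch the states together with cutoffs that vary on the middle thirds of the gaps. The error in \eqref{marked} is $O(e^{-\nu L})$ for some $\nu>0$. Patching the inverses in the same way gives an approximate inverse of $\cL$ with error $O(1/L)$, also in the weighted norms of \eqref{green}. Hence \eqref{green} holds on the cylinder, uniformly in $L$. The implicit function theorem gives the solution, which at $\eps=0$ is within $O(e^{-\nu L})$ of the patched one. Since $\lambda$ and its derivatives are $O(\sum_je^{-\gamma|x-x_j|})$, the formulas \eqref{TM} give the uniform bounds and (i).

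For (ii), let $g$ be the $p$-derivative of the left side of \eqref{marked} at fixed $\eta$. Put
\[
v=\del_{z_i}\eta=\cL^{-1}\chi_i,\qquad w=\del_p\eta=-\cL^{-1}g .
\]
Then $\del_pE_i=\la v,g\ra$. Approximate $v$ near the bead $i$ by the solution on that bead alone. Near a bead $k$ to its right, approximate it by
\[
a_i^+t_{i+1}\cdots t_{k-1}\,e^{-\pi(x_k-x_i)}U_k(x-x_k,\psi).
\]
Proceed in the same way to the left, and cut off at distance $\ell/2$. The leading terms match in each gap. So the residual is $O(e^{-\nu L}e^{-\pi|x-x_i|})$, with a smaller $\nu$, plus $O(e^{-\pi\ell/2})$. Apply \eqref{green} with $(\pi-\vartheta)\ell<\nu L/2$. The approximation then has error $o(e^{-\pi|x-x_i|})$ for $|x-x_i|\le\ell/4$. This proves \eqref{chain} for the values of the functions. The same construction applies to $w$.

It remains to treat the gradient $\del_p\del_{z_i}T$ and the symbol $-\del_p\del_{z_i}M$. These are integrals in $x$, with coefficients $O(\sum_k e^{-\gamma|x-x_k|})$, of three kinds of terms. The first kind is bilinear in $(v,w)$. The second is a product of $v$ with $\del_p\lambda$ or its derivatives. The third is linear in $\del_p\del_{z_i}\eta$, which is $\cL^{-1}$ of a sum of terms of the first two kinds. By \eqref{green}, all are $O(e^{-\vartheta d})$.

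If $d\le\ell/8$, the approximations above show that $e^{\pi d}$ times a term of the first two kinds is bounded on the cylinder. They also show that it converges on bounded neighborhoods of each bead, uniformly in $(z,B)$. By \eqref{green}, so does $e^{\pi d}\del_p\del_{z_i}\eta$. Hence the integrals converge in $C^\alpha$.
\end{proof}

On an empty bead, $a^\pm$ are nonzero constants. Applying \eqref{chain} to a single bead next to one or two empty ones shows that each of $a^\pm$, $t$ and $e$ belongs to $\cF$.

\section{A bead at a fold}

We need a flow without stagnation points whose linearization has a kernel. Curvature lowers the spectrum of a channel, as it does for a waveguide \cite{es}. We use a channel that follows a large circle through an angle greater than $\pi$.

\begin{lem}\label{unstable}
For some $\gamma$ there are a bead, a polynomial $B_*$ with $B_*'''>0$, and a solution of \eqref{semi} with $\inf\Psi_y>0$, such that the bottom of the Dirichlet spectrum of $-\Delta+\lambda B_*''(\Psi)$ is the eigenvalue $0$.
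\end{lem}

\begin{proof}
\emph{Step 1: an infinite channel.} Let $\Gamma$ be a smooth embedded curve, with arclength $\mathsf s$. Choose it to follow the real axis in the positive direction outside a compact set, and to be an arc of a unit circle for $|\mathsf s|\le7\pi/8$. Choose a smooth $A(\mathsf s)\ge1$ equal to $1$ for $|\mathsf s|\le3\pi/4$, and to a large constant $A_\infty$ for $|\mathsf s|\ge13\pi/16$. Taking $A-1$ to vanish like $e^{-1/\mathsf s}$, we have $|A^{(j)}|\le C_j(A-1)^{3/4}$ for $j\ge1$.

Dilate $\Gamma$ by a large factor $R$. Let $l=R\mathsf s$ and $n\in[-3,3]$ be tangential and normal coordinates. We solve $\Delta\varphi+\varphi=0$ approximately, with $\varphi=0$ and $\varphi_n=A$ at $n=0$. To do so, solve the ordinary differential equation in $n$, and treat the tangential part of $\Delta$ by iteration. Each iteration gains $R^{-2}$. After five iterations the error is $O(R^{-12})$, and is supported in a set of area $O(R)$. Cut it off in $n$ and convolve with a decaying real fundamental solution. This gives an exact solution for $|n|<5/2$, with a correction that is $O(R^{-11})$ in $C^2$ and tends to zero at infinity.

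Everywhere $\varphi=A\sin n+O(1/R)$ in $C^2$. On the circular part,
\[
\varphi=A\rho(n)+O\big(R^{-2}(A-1)^{3/4}+R^{-11}\big),\qquad
\varphi_l=O\big(R^{-1}(A-1)^{3/4}+R^{-11}\big),
\]
where $\rho$ is the radial solution with $\rho(0)=0$ and $\rho'(0)=1$. Let $n_\pm\approx\pm\pi/2$ be its critical points, and put $c_\pm=\rho(n_\pm)\mp R^{-6}$. By Young's inequality, the error in $\varphi$ is at most $(A-1)/4+CR^{-8}$. So for every $l$, the extreme values of $\varphi(l,\cdot)$ near $\pm\pi/2$ lie beyond $c_\pm$ by at least $\frac12(A-1+R^{-6})$. Between these extrema, the set $\{c_-\le\varphi\le c_+\}$ is a channel on which
\[
\varphi_n\gtrsim(A-1+R^{-6})^{1/2},\qquad |\varphi_l|\lesssim\varphi_n/R .
\]

The channel contains the sector $|l|\le3\pi R/4$, $n_-+CR^{-3}\le n\le n_+-CR^{-3}$. The function $\rho'$ is positive between $n_-$ and $n_+$, vanishes there, and solves the Helmholtz equation with angular wave number $1$. The sector admits the wave number $2/3$. Its first Dirichlet eigenvalue is therefore at most $1-(\frac59+o(1))R^{-2}$. Thus $-\Delta-1$ has negative spectrum in the channel. Its essential spectrum is positive, since the ends have width $O(1/A_\infty)$. Eigenvalues increase strictly when the channel shrinks, so after lowering $c_+$ slightly, $0$ is not an eigenvalue.

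Map $S$ conformally onto the channel by $Z$. The walls are uniformly analytic and converge to parallel lines. So $Z'$ extends to a wider strip, and tends at both ends to a positive constant of size $O(1/A_\infty)$. By the maximum principle, $\arg Z'$ is within $O(1/R)$ of the direction of $\Gamma$. Hence $\Psi=(\varphi\circ Z-c_-)/(c_+-c_-)$ solves \eqref{semi} with $B''=-1$, and $|\Psi_x|\le\Psi_y/100$. We now fix $R$.

\emph{Step 2: closing the ends.} Replace $Z'$ by $Z'/(1+h\cosh(\zeta/10))$. As $h\to0$, the new map converges locally to $Z$. Outside a fixed compact set its derivative has argument less than $1/15$ in modulus, and its tips recede to $\pm\infty$ in asymptotically horizontal directions. After a translation and a small rotation, it is therefore a bead with $\gamma=1/10$.

The new factor satisfies $\lambda_h\le\lambda$, so it is uniformly small on the ends. The operators $\Delta+\lambda_h$ are uniformly invertible on bounded functions. Otherwise the maximum principle on the ends, together with local compactness, would produce a bounded null solution for $h=0$. Such a solution decays, and this has been excluded. So the solutions of \eqref{semi} converge locally in $C^1$. Far enough along the ends, $\nabla(\Psi-y)$ is small uniformly in $h$, since $A_\infty$ is large.

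Fix a small $h$, and then add a small positive multiple of $\Psi^2$ to $B'(\Psi)$. The implicit function theorem gives a solution with $\inf\Psi_y>0$ and $|\Psi_x|\le\Psi_y/10$. Its linearization still has negative spectrum.

\emph{Step 3: reaching the kernel.} The bottom of the spectrum on $\{\Psi<\psi_1\}$ is continuous in $\psi_1$. It is negative for $\psi_1=1$ and positive for small $\psi_1$. Choose $\psi_1$ where it vanishes. It is then an eigenvalue, since the essential spectrum is positive.

The upper boundary of $\{\Psi\le\psi_1\}$ is a uniformly analytic graph of slope at most $1/10$, converging exponentially to $y=\psi_1$. The conformal map $W$ from $S$ onto this set thus has $|\arg W'|\le1/10$, and $W'\to\psi_1$ exponentially. Composing with $W$ gives a bead with $\gamma=\psi_1/10$. The function $\Psi\circ W/\psi_1$, with the rescaled $B$, has the required properties.
\end{proof}

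Call this bead $G_0$, and give it a mark $\chi$. We write $\psi$ also for the identity function on $[0,1]$.

\begin{prop}\label{fold}
The flow above is a state on $G_0$. For $B$ near $B_*$ there is a point $z_*(B)$ at which $\del_zE=0$. Evaluate
\[
P(B)=E,\qquad C(B)=\tfrac12\del_z^2E,\qquad a^\pm(B)
\]
at that point. Then $P(B_*)=0$, while $C(B_*)$, $a^\pm(B_*)$ and $DP(B_*)\psi$ are nonzero.

Given a continuous linear functional $I$ with $I(\psi)\neq0$, we may also arrange that $I(B_*)\ne0$, without changing $\gamma$.
\end{prop}

\begin{proof}
Let $V>0$ be the null eigenfunction. Under the substitution $v\mapsto\Psi_yv$, the form $\la D\cN v,v\ra$ becomes that of $-\Delta+\lambda B_*''(\Psi)$. So it is nonnegative, with kernel spanned by $v=V/\Psi_y$. Normalize $\la\chi,v\ra=1$. It follows that $\cL$ is injective, $\cL^{-1}\chi=v$, and $E=\del_zE=0$.

If $\del_z^2E$ vanished too, we could differentiate \eqref{semi} twice in $z$ and pair the result with $V$. This would give $\int\lambda B_*'''V^3=0$, which is false. Next, $DP(B_*)\psi=-\la v,\lambda\ra\ne0$, as in \eqref{DE}. Finally, comparison on the ends gives $V\ge c_\delta e^{-(\pi+\delta)|x|}s$ for every $\delta>0$. Hence $a^\pm\ne0$.

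For the last assertion, use the tap $H=Z'\xi$ with $\xi=ie^{-\delta\zeta^2}$, and view $\xi$ as a vector field. Then $(\Delta-\lambda B_*'')(\xi\cdot\nabla\Psi)=B_*'\del_\eps\lambda$. Consequently
\[
\del_\eps E=-\int_S VB_*'\,\del_\eps\lambda=\int_{\del S}\operatorname{Im}\xi\;\Psi_y\,\del_\nu V .
\]
This is negative for small $\delta$, by Hopf's lemma and dominated convergence. We can therefore replace $B_*$ by $B_*+\kappa\psi$, for any small $\kappa$, and restore $P=0$ by choosing $\eps$. The other properties persist. All but at most one value of $\kappa$ give $I(B_*+\kappa\psi)\ne0$.
\end{proof}

\section{A force with a strict minimum}

Suppose $G_0$ is followed by unmarked beads $G_1,\dots,G_N$ with taps. By \eqref{chain}, the taps act on $G_0$ through the functional
\begin{equation}\label{force}
a^+(B)\sum_{j=1}^Nt_1(B)\cdots t_{j-1}(B)\,e_j(B).
\end{equation}
We call this a \emph{force} of the chain. The forces of a given chain form a vector space. The goal of this section is Proposition \ref{sensor}, which produces a limit of forces having a strict minimum on $\{P=0\}$.

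\subsection{Small beads}

Every unmarked bead $G$ carries the state $\eta=0$ at $B=0$. So $t_G$ and $e_{G,H}$ are defined near $B=0$, with $t_G(0)=1$ and $e_{G,H}(0)=0$. Dilation by $\delta$ multiplies $\lambda$ by $\delta^2$, and therefore
\begin{equation}\label{scale}
t_{\delta G}(B)=t_G(\delta^2B),\qquad e_{\delta G,\delta H}(B)=e_{G,H}(\delta^2B).
\end{equation}
For small $\delta$ these are defined on a fixed ball about $B_*$, and $t_{\delta G}\to1$ in $\cF$.

\begin{lem}\label{dense}
For the bead $R_1$, as $H$ ranges over all taps, each of the three families of functions of $y$
\[
\int\del_\eps\lambda\,dx,\qquad \Lambda_H=\int e^{-\pi x}\del_\eps\lambda\,dx,\qquad W_H=\int e^{-\pi x}\del_\eps(\lambda^2)\,dx
\]
is dense in $C^m([0,1])$, for every $m$.
\end{lem}

\begin{proof}
Up to constant factors, the families are $\Re\int\overline{A_1}A_2H'e^{-kx}dx$. Here $(A_1,A_2,k)$ is $(Z',1,0)$, $(Z',1,\pi)$ or $(Z'^2,Z',\pi)$. Let a real distribution $\mu$ in $y'=y-\frac12$, supported in $|y'|\le\frac12$, annihilate one of them. Since $iH$ is also a tap, we may drop $\Re$.

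Take $H'$ to be a combination of the functions $e^{k\zeta}e^{-(\zeta-a)^2}/A_2$, $a\in\R$. The only restriction is $\int H'=0$. After a shift of contour we find a constant $c$ such that, for all $a$,
\[
\Big\la\mu,\ e^{iky'}\!\int_\R A_1(x)e^{-(x+2iy'-a)^2}dx\Big\ra=c\int_\R\frac{e^{kx}e^{-(x-a)^2}}{A_2(x)}\,dx .
\]
As $a\to+\infty$, the left side tends to zero and the integral on the right does not. Hence $c=0$. Taking the Fourier transform in $a$ shows that the entire function $\varpi\mapsto\la\mu,e^{(ik+2\varpi)y'}\ra$ vanishes on an interval. Thus $\mu=0$.
\end{proof}

\begin{lem}\label{small}
(i) As $\delta\to0$, $\delta^{-2}e_{\delta R_1,\delta H}$ converges in $\cF$ to a linear functional. The closure of these functionals contains $B\mapsto\int gB$ whenever $\int g=0$ and $g\in C^{\alpha'}$ for some $\alpha'>\alpha$.

(ii) $\delta^{-2}(t_{\delta G}-1)$ converges in $\cF$ to a linear functional $\tau_G$. If $b\in L^2$ and $\tau_G(b)=0$ for all beads $G$, then $b$ is affine.

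(iii) The symbols $\sigma(e_{R_1,H})(0)$ are dense in $\{\sigma\in C^0:\int\sigma s^2=0\}$.

(iv) For some $h$ and $H$, the function $B\mapsto\int\sigma(e_{R_h,H})(B)\,s^2d\psi$ vanishes at $B=0$, and its differential $I$ there satisfies $I(\psi)\ne0$.
\end{lem}

\begin{proof}
By \eqref{scale}, the limits in (i) and (ii) are the differentials at $B=0$.

(i) The limit is $-\int B's\Lambda_H$, with gradient $(s\Lambda_H)'$. Every smooth function of mean zero has the form $(s\Lambda)'$ with $\Lambda$ smooth. Now use Lemma \ref{dense}.

(ii) For smooth $B$, the function $\Psi_yU$ solves $\Delta V=\lambda B''V$. Pairing this equation with $e^{\pi x}s$ gives
\[
\tau_G(b)=-\frac1\pi\int_0^1b\,\Big(s^2\int\lambda\,dx\Big)''dy .
\]
Vary $G$ about $R_1$ by taps. By Lemma \ref{dense}, if all $\tau_G(b)$ vanish then $b''=0$ in $(0,1)$.

(iii) For a smooth function $\varrho$, a change of variables gives
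\[
\int M\varrho\,d\psi=\iint\lambda^2\varrho(\Psi)|\nabla\Psi|^{-2}dx\,dy .
\]
Take $B=\kappa\psi$, with $\kappa$ a small constant. Place an empty marked bead at distance $L$ to the left of the given one. Away from the mark the equation is $\Delta\Psi=\kappa\lambda$, which is linear. Under the normalization in \eqref{chain}, $\del_z\Psi$ tends to $-e^{-\pi x}s$ near the given bead. The normalized $\del_z\del_\eps\Psi$ tends to zero there, since its Laplacian is bounded and supported at the mark. Therefore
\begin{equation}\label{symb}
\int\sigma(e)(\kappa\psi)\,\varrho\,d\psi=\iint\del_\eps\del_a\frac{\lambda^2\varrho(\Psi)}{|\nabla\Psi|^2}\Big|_{a=\eps=0}dx\,dy,
\qquad \Psi=y+ae^{-\pi x}s+\kappa q ,
\end{equation}
where $\Delta q=\lambda$ and $q=0$ on $\del S$.

For $\kappa=0$ the right side is $\int W_H(s\varrho'-2s'\varrho)\,dy$. Hence, for any bead,
\[
\sigma(e)(0)=-s^{-2}(s^3W_H)' ,
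\]
and this is orthogonal to $s^2$. Conversely, if $\sigma$ is smooth and $\int\sigma s^2=0$, then $-s^{-3}\int_0^y\sigma s^2$ is smooth on $[0,1]$. So (iii) follows from Lemma \ref{dense}.

(iv) Take $\varrho=s^2$. At $\kappa=0$, the function $\varrho(\Psi)|\nabla\Psi|^{-2}$ has zero $a$-derivative pointwise. Using this, we differentiate \eqref{symb} in $\kappa$ and find
\[
I(\psi)=2\pi\iint e^{-\pi x}s\;\del_\eps\big(\lambda^2\,\mathcal Dq\big)\,dx\,dy,\qquad
\mathcal Dq=-\pi q+s^2q_x+\frac{ss'}\pi q_y .
\]
Note that $\mathcal D(e^{\pi x}s)=0$. Since $\del_\eps q$ is a multiple of $e^{\pi x}s$ plus $O(e^{2\pi x})$ at $-\infty$, the integral converges uniformly in $h$. We may thus let $h\to0$. Then $\lambda=1$, $q=q_0=y(y-1)/2$, and $\del_\eps\lambda=2\Re H'$.

Choose $H$ with $\int H'e^{-\pi\zeta}d\zeta=\frac12$, so that $\Lambda_H=s$. The term in which $\del_\eps$ falls on $\lambda^2$ contributes to the double integral
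\[
2\int_0^1s^2\Big(-\pi q_0+\frac{ss'}\pi q_0'\Big)dy=-2\pi\int_0^1s^2q_0\,dy-\frac1{2\pi}\int_0^1s^4dy .
\]
For the other term, let $k<\pi$. The equation $\Delta\del_\eps q=\del_\eps\lambda$ gives
\[
\int e^{-kx}\del_\eps q\,dx=\Big(\frac1{k^2-\pi^2}+O(1)\Big)s+O(\pi-k).
\]
Also $e^{-kx}\mathcal D(e^{kx}s)=(k-\pi)s^3$. Letting $k\to\pi$, we see that this term contributes $\frac1{2\pi}\int s^4$. Thus
\[
I(\psi)\longrightarrow-4\pi^2\int_0^1s^2q_0\,dy>0\qquad(h\to0).\qedhere
\]
\end{proof}

\subsection{Construction of the force}

From now on $B_*$ is chosen, by Proposition \ref{fold}, so that $I(B_*)\ne0$ for the functional $I$ of Lemma \ref{small}(iv).

\begin{prop}\label{sensor}
There are $J,J^0,m\in\cF$ with the following properties.
\begin{enumerate}
\item[(i)] $m(B_*)\ne0$, $J^0(B_*)=1$, $J(B_*)=0$, $\nabla J(B_*)=0$, and $\sigma(J)(B_*)>0$.
\item[(ii)] $D^2J(B_*)$ is coercive in $L^2$ on $\{b:\int b=0,\ DP(B_*)b=0\}$.
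\item[(iii)] There are chains having two forces arbitrarily close in $\cF$ to $J$ and $J^0$, and with $a^+t_1\cdots t_N$ arbitrarily close to $m$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: the symbol.} By \eqref{scale},
\[
\sigma(e_{\delta G,\delta H})(B_*)=\delta^4\sigma(e_{G,H})(\delta^2B_*).
\]
By Lemma \ref{small}(iii), the closed span of these functions in $C^0$ contains the hyperplane orthogonal to $s^2$. By (iv), one of them has integral $\delta^6I(B_*)+O(\delta^8)\ne0$ against $s^2$. So the span is dense. We can therefore fix small beads $G_1,\dots,G_n$, with taps, such that
\[
\sum_j\sigma(e_j)(B_*)>0\ \text{ on }[0,1],\qquad t_j(B_*)\ne0 .
\]
Put $m_j=a^+t_1\cdots t_{j-1}$ and $m=m_{n+1}$.

Call a functional \emph{attainable} if it is a limit of forces of chains obtained from this one by inserting further beads, all of whose partial products of transmissions tend to $1$. Attainable functionals form a closed vector space, and finitely many can be attained at once.

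Insert $\delta R_1$ before $G_j$, or at the end, and let $\delta\to0$. This shows that $m_j\mathsf l$ is attainable for every linear functional $\mathsf l$ as in Lemma \ref{small}(i). Fix such an $\mathsf l_0$ with $\mathsf l_0(B_*)=1$, and put
\[
J^0=\frac{m\,\mathsf l_0}{m(B_*)},\qquad J^1=\sum_{j=1}^n\frac{m_j}{m_j(B_*)}\big(e_j-e_j(B_*)\mathsf l_0\big).
\]
Each bracket vanishes at $B_*$. So $J^1(B_*)=0$ and $\sigma(J^1)(B_*)=\sum\sigma(e_j)(B_*)>0$.

\emph{Step 2: squares.} Append two copies of $\delta G$, with transmission $t$. Put much smaller copies of $R_1$ before, between and after them. In the limit their taps give $J^0$, $tJ^0$ and $t^2J^0$. Hence they give $\delta^{-2k}(t-t(B_*))^kJ^0$ for $k=1,2$. Letting $\delta\to0$, we see that
\begin{equation}\label{squares}
J^0(B)\,\big(\tau_G(B-B_*)\big)^k,\qquad k=1,2,
\end{equation}
are attainable. Their values and symbols vanish at $B_*$.

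\emph{Step 3: the gradient.} Since $B_*$ is not affine, some $\tau_G(B_*)$ is nonzero. Add to $J^1$ a multiple of \eqref{squares} with $k=1$, so that the gradient $g$ at $B_*$ satisfies $\int gB_*=0$. Since $B_*$ is smooth and Section 3 applies with any H\"older exponent, $g\in C^{\alpha'}$ for some $\alpha'>\alpha$. Now subtract $m(B)m(B_*)^{-1}\int gB$. The result $J^2$ has zero value, zero gradient and positive symbol at $B_*$.

\emph{Step 4: coercivity.} Choose beads $G^{(k)}$ so that the $\tau_{G^{(k)}}$ are dense, in $L^2$, in the set of all $\tau_G$. We claim that
\[
Q_r(b)=D^2J^2(B_*)[b,b]+r\sum_{k\le r}\tau_{G^{(k)}}(b)^2
\]
is coercive on the subspace in (ii) for large $r$.

Otherwise there are unit vectors $b_r$ in that subspace with $Q_r(b_r)\le1/r$. Any weak limit is annihilated by all $\tau_G$, and so is affine. Since $DP(B_*)\psi\ne0$, it is constant, hence zero. The compact part of the Hessian then tends to zero on $b_r$. So $\liminf Q_r(b_r)\ge\min\sigma(J^2)(B_*)>0$, a contradiction. Adding to $J^2$ the corresponding functionals \eqref{squares} with $k=2$ gives $J$.
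\end{proof}

\section{Construction of the isolated flow}

\subsection{Eight coupled folds}

Indices in this section run over $\mathbb Z/8\mathbb Z$. Write $(\Delta\xi)_i=\xi_{i-1}-2\xi_i+\xi_{i+1}$ and $\one=(1,\dots,1)$.

\begin{lem}\label{algebra}
There are $\xi^0,\varkappa,\mu\in\R^8$, with $\mu_0=4$, such that the functions
\[
g_i(\xi,p)=p+\xi_i^2+(\Delta\xi)_i+\varkappa_i
\]
vanish at $(\xi^0,0)$ and have the following properties there. The sum $\sum\mu_ig_i$ has zero differential. The differentials $dg_1,\dots,dg_7$ are independent. The Hessian of $\sum\mu_ig_i$ is positive definite on their common kernel.
\end{lem}

\begin{proof}
Put
\begin{align*}
D&=(\tfrac12,3,-2,1,1,1,-2,3),\\
\mu&=(4,-1,-1,-1,2,-1,-1,-1),\\
\nu&=(0,-\tfrac12,\tfrac12,\tfrac12,-2,\tfrac12,\tfrac12,-\tfrac12).
\end{align*}
Let $\xi^0=\one+D/2$, and choose $\varkappa$ to make the $g_i$ vanish. Then $dg=A\,d\xi+\one\,dp$, where $(A\xi)_i=\xi_{i-1}+D_i\xi_i+\xi_{i+1}$. One checks that $A\mu=0$, $A\nu=-\one$ and $\sum\mu_i=0$.

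The symmetric matrix $A$ commutes with $i\mapsto-i$. An even null vector is determined by $\xi_0$. An odd one has $\xi_0=\xi_4=0$, while the recurrence gives $\xi_4=10\xi_1$. So $\ker A=\R\mu$. Hence $dg$ has range $\mu^\perp$, and its kernel is spanned by $(\mu,0)$ and $(\nu,1)$. In this basis the form $\sum\mu_i\xi_i^2$ has the positive definite matrix
\[
\begin{pmatrix}66&-7\\-7&13/2\end{pmatrix}.\qedhere
\]
\end{proof}

\subsection{The domain and the proof of the theorem}

Given a chain $G_1,\dots,G_N$, place $G_0,G_1,\dots,G_N$ at $x=0,L,\dots,NL$. Repeat this eight times, with period $(2N+1)L=\ell/8$. In \eqref{glue}, give the $k$th repetition the factor $e^{ik\pi/4}$.

\begin{lem}\label{embed}
For large $L$ and small real $\eps$, the map $Z$ embeds the cylinder in the plane. Its image is a doubly connected domain with analytic boundary.
\end{lem}

\begin{proof}
At $\eps=0$ we have $Z'(\zeta+\ell/8)=e^{i\pi/4}Z'(\zeta)$. So $Z$ is single-valued, and taps do not affect this. Near each $x_j$, $Z$ converges in $C^1$ to a rigid copy of the bead. These copies are strung tip to tip along a regular octagon, and lie in disjoint open rhombi.

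Consider a neck $x_j+X\le x\le x_{j+1}-X$, with $X$ large and fixed. There $Z'$ is, up to a small relative error, the sum of two terms whose arguments lie in an interval of length less than $\pi/2$. So $Z'$ takes values in an open half-plane, and $Z$ is injective on this convex set. The image of the neck lies within $O(e^{-\gamma X})+o(1)$ of the common tip.

Suppose two distinct points had the same image, along a sequence $L\to\infty$, $\eps\to0$. Passing to a subsequence, either both stay at bounded distance from the same $x_j$, or both lie in the same neck. Each case is impossible.
\end{proof}

\begin{theo}\label{main}
Let $0<\beta<1$. There are a bounded doubly connected domain $\Omega\subset\R^2$ with real-analytic boundary, a steady flow $u_*\in C^\infty(\overline\Omega)$ without zeros, and $r>0$, such that every steady flow $u$ with bounded vorticity and $\|u-u_*\|_{C^\beta}<r$ is a constant multiple of $u_*$.
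\end{theo}

\begin{proof}
\emph{Step 1: the limit $L\to\infty$.} Fix a chain and forces $J_0,\dots,J_7$ of it. Form the closed chain above, and put $c=e^{-\pi\ell/8}$.

At $\eps=0$, the function $E_i(z\one,B)$ of the scalar $z$ does not depend on $i$, by symmetry. By Propositions \ref{gluing}(i) and \ref{fold}, it has a critical point $z_L(B)\to z_*(B)$, with critical value $P_L(B)\to P(B)$. At this point the symmetric matrix $\del_{z_j}E_i$ has zero row sums. By Proposition \ref{gluing}(ii), its entries with $j\ne i,i\pm1$ are $o(c)$, and
\[
c^{-1}\del_{z_{i\pm1}}E_i\longrightarrow k(B):=-\pi a^+a^-t_1\cdots t_N .
\]

Now turn on the taps of $J_i$ in the $i$th repetition, giving the tap on $G_j$ the amplitude $c^2e^{\pi jL}$. These amplitudes are $O(c^{3/2})$, so terms quadratic in them are $O(c^3)$. By \eqref{chain}, their linear effect on $E_i$ is $c^2(J_i+o(1))$. Their effect on the other equations is $o(c^2)$, since the other marks are at distance at least $(N+1)L$. Taylor's formula therefore gives, in $\cF$ and for bounded $\xi$,
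\begin{equation}\label{limit}
\frac{E_i(z_L(B)\one+c\xi,B)-P_L(B)}{c^2}\longrightarrow C(B)\xi_i^2+k(B)(\Delta\xi)_i+J_i(B).
\end{equation}

\emph{Step 2: the model system.} Take $J,J^0,m$ from Proposition \ref{sensor}. Put $C_*=C(B_*)$ and $k_*=-\pi a^-(B_*)m(B_*)$, and let $h_*=k_*^2/C_*\neq0$. For a large constant $K$, use the variables $(\xi,p,b)$, with $\int b=0$ and
\[
B=B_*+K^{-1/2}b,\qquad z=z_L(B)\one+c\,\frac{k_*}{C_*}\,\xi .
\]
The system $E_0=\dots=E_7=0$ is equivalent to the vanishing of the nine functions
\[
\tilde g_i=p+\frac{E_i-P_L(B)}{h_*c^2}\quad(0\le i\le7),\qquad \tilde g_*=K^{1/2}\big(P_L(B)-h_*c^2p\big).
\]
For $\tau\in[-1,1]$, choose the chain and its forces, by Proposition \ref{sensor}(iii), so that
\[
J_0\approx h_*\big((\varkappa_0+\tau)J^0+KJ\big),\qquad J_i\approx h_*\varkappa_iJ^0\quad(i\ne0).
\]
First take $K$ large, then make these approximations sufficiently precise, and finally take $L$ large. By \eqref{limit}, the nine functions are then as close as we wish in $\cF$, on a fixed ball about $(\xi^0,0,0)$, to
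\[
g_0+\tau+\tfrac12D^2J(B_*)[b,b],\qquad g_1,\dots,g_7,\qquad DP(B_*)b .
\]

\emph{Step 3: conclusion.} Replace $\tilde g_0$ by $\frac14\sum\mu_i\tilde g_i$. By Lemma \ref{algebra} and Proposition \ref{sensor}, the hypotheses of Lemma \ref{isola} hold. So for some $\tau$ the system has an isolated real zero. Fix this $\tau$, and let $\Omega$ be the domain given by Lemma \ref{embed}.

The zero is a critical point of a combination $\sum\theta_i\tilde g_i+\theta_*\tilde g_*$ with positive symbol. Stationarity in $p$ forces the terms containing $p$ and $P_L$ to cancel. The combination is therefore a nonzero multiple of $\sum\theta_iE_i$. Stationarity in $\xi$ and $b$ gives $\sum\theta_i\del_zE_i=0$ and $\sum\theta_i\nabla E_i=0$. By the chain rule for symbols, $\sum\theta_i\sigma(E_i)$ has no zero on $[0,1]$.

By Lemma \ref{reduced}, the corresponding steady flow $u_*$ is smooth on $\overline\Omega$. It has no zeros, because $\Psi_y>0$. Lemma \ref{fluid} shows that it is isolated modulo scaling.
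\end{proof}

\end{document}
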